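\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem*{TA}{\sc theorem A}
\newtheorem*{TAP}{\sc theorem A'}
\newtheorem{thm}{\sc theorem}[section]
\newtheorem{pro}[thm]{\sc proposition}
\newtheorem{lem}[thm]{\sc lemma}
\newtheorem{cor}[thm]{\sc corollary}
\newtheorem{clm}[thm]{\sc claim}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{\sc definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{\sc remark}

\def\R{{\bf R}}
\def\Z{{\bf Z}}
\def\S{{\bf S}}
\def\FF{{\mathcal F}}
\def\id{{\rm id}}
\def\bb{b^{(2)}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Int}{Int}

\begin{document}

\title[Essential foliations and $L^2$-Betti numbers]{Essential foliations of codimension one and $L^2$-Betti numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
If a closed manifold, of any dimension, carries a codimension-one foliation with no null-homotopic closed transversal, for instance a real analytic one, then all its $L^2$-Betti numbers vanish. Consequently, an oriented cobordism class contains an analytically foliated manifold if and only if its signature is zero. For Haefliger structures, we obtain Morse inequalities. We also prove that compact leaves minimize every $L^2$-Betti number in their homology class, extending a theorem of Thurston from dimension three to all dimensions. The main tool is an invariant random total order on the space of leaves.
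\end{abstract}

\maketitle

\section{introduction}

\subsection{Essential foliations}
In codimensions two and more, foliations obey an h-principle. Meigniez \cite{mei21} showed that this persists when the foliation is required to be quasi-complementary to a given one. His theorem leaves out codimension one, where the holes created by the construction cannot be filled in place. Thurston \cite{thu76} filled such holes by a global process, and so proved that a closed connected manifold has a smooth codimension-one foliation as soon as its Euler characteristic vanishes. Haefliger \cite{hae58} had shown that no such statement holds in the real analytic class.

In this paper, we find a homological obstruction behind Haefliger's theorem. It is valid in every dimension and for every fundamental group.

\medbreak
Consider for example $M=\Sigma\times\S^3$, where $\Sigma$ is a closed orientable surface of genus $g\ge2$. The Reeb foliation of $\S^3$ pulls back to a smooth foliation of $M$. The group $\pi_1M$ maps onto a nonabelian free group, so it is infinite, has exponential growth, and acts analytically on the line in many ways. Thus $M$ passes the classical tests for the existence of an analytic foliation of codimension one. We shall see that it has none, because its first $L^2$-Betti number is $2g-2$.

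Manifolds and foliations are smooth unless otherwise stated, and foliations have codimension one.

\begin{dfn}
A foliation is \emph{essential} if none of its closed transversals is null-homotopic.
\end{dfn}

\begin{thm}[Haefliger \cite{hae58}; see also \cite{cc00}, Chapter 7]\label{hae}
If a foliation of a manifold, compact or not, is not essential, then some leaf contains a loop which is null-homotopic in the manifold, and whose holonomy germ is nontrivial but equal to the identity on one side.
\end{thm}

(To get a null-homotopic loop, apply the usual statement in the universal cover.) Hence every transversely analytic foliation is essential, and so is every foliation whose leaves are $\pi_1$-injective.

On closed $3$-manifolds, foliations without Reeb components are essential, and they constrain the topology strongly, by the work of Novikov \cite{nov65} and Thurston \cite{thu86}. In higher dimensions, tautness gives no constraint: Meigniez \cite{mei17} builds foliations with all leaves dense whenever the Euler characteristic is zero. The classical obstructions to essential foliations in these dimensions concern the fundamental group. It must be infinite; and, in the cooriented case, it must have exponential growth or map onto $\Z$ (Plante \cite{pla75}).

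Write $\bb_k(M)$ for the $L^2$-Betti numbers of the universal cover of $M$. The vocabulary for Haefliger structures is recalled in Section \ref{recall}.

\begin{TA}
Let $M$ be a closed connected manifold.
\begin{enumerate}
\item[(i)] If $M$ carries an essential foliation, in particular a real analytic one, then $\bb_k(M)=0$ for every $k$.
\item[(ii)] Every essential cooriented $\Gamma_1$-structure on $M$ with Morse singularities has at least $\bb_k(M)$ singularities of index $k$, for every $k$. This applies in particular to the analytic structures.
\end{enumerate}
\end{TA}

\begin{rmk}
For a fibration over the circle, (i) is L\"uck's theorem on mapping tori \cite{luc94}. Part (ii) is due to Novikov and Shubin \cite{ns86} for Morse functions, and to Farber \cite{far00} for closed $1$-forms. In all these cases there is a transverse invariant measure. Theorem A requires none, and allows the space of leaves to branch on both sides. For Reebless foliations of $3$-manifolds, (i) follows from Novikov's theorem, geometrization and the computations of Lott and L\"uck \cite{ll95}; our proof uses neither of the last two.
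\end{rmk}

\begin{rmk}
By Theorem \ref{hae}, if one of the $L^2$-Betti numbers of $M$ is nonzero, then \emph{every} foliation of $M$ has a leaf which has one-sided holonomy and is not $\pi_1$-injective. The case of $\bb_0$, which is nonzero exactly when $\pi_1M$ is finite, is the classical one.
\end{rmk}

\begin{cor}\label{top}
Let $M$ be a closed connected $n$-manifold with an essential foliation.
\begin{enumerate}
\item The group $\pi_1M$ has at most two ends, and its deficiency is at most $1$.
\item If $M$ is oriented, then its signature is zero.
\item If $n\ge3$ and $M=M_1\#M_2$, then either one summand is a simply connected rational homology sphere, or both summands have fundamental groups of order $2$.
\end{enumerate}
\end{cor}

No hypothesis on the fundamental group alone can restore Thurston's theorem in the analytic class:

\begin{cor}\label{groups}
For every finitely presented group $\pi$ and every $n\ge5$, some closed $n$-manifold with fundamental group $\pi$ and Euler characteristic zero has no essential foliation.
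\end{cor}

Up to cobordism, which is the point of view of the ``c-principle'' in \cite{mei21}, the existence problem gets a complete answer.

\begin{cor}\label{cob}
An oriented cobordism class of dimension at least $2$ contains a manifold with a real analytic codimension-one foliation if and only if its signature is zero.
\end{cor}

In the smooth class, Thurston's theorem shows that the signature only has to be even. For a given manifold, we prove no converse to Theorem A.

\subsubsection{About the proof}
We establish a Theorem A' about equivariant Morse maps to non-Hausdorff $1$-manifolds. A transverse flow gives a chain map $\psi$, homotopic to the identity, which sends each simplex of the universal cover strictly lower in the space of leaves. So $1-\psi$ is unitriangular for a partial order. If the order were total and invariant, a Gram--Schmidt argument would show that $1-\psi$ is injective on square-summable chains. I take this argument from Linnell's work on orderable groups \cite{lin92}; it goes back to Helson and Lowdenslager \cite{hl58} and to Arveson \cite{arv67}.

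We cannot count on an invariant total order. However, a \emph{random} total order with an invariant law is enough, and we show that the space of leaves always has one extending the transverse order. The formula defining it is an adaptation of the one by which Dicks and \v Suni\'c order oriented trees \cite{ds20}. Zhao \cite{zha23} orders leaf spaces of taut foliations of $3$-manifolds in a similar way, assuming that the sets of nonseparated leaves can be ordered equivariantly. Choosing these local orders at random removes the assumption. Some special feature of the partial order is needed here, since invariant partial orders need not have invariant random total extensions \cite{glm24}.

\subsection{Compact leaves}
Thurston \cite{thu86} proved that a compact leaf of a cooriented Reebless foliation of a closed oriented $3$-manifold minimizes the genus in its homology class. Theorem A' also gives a version of this result in every dimension.

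For a closed hypersurface $N\subset M$, let $\bb_k(N\subset M)$ be the $k$-th $L^2$-Betti number of the preimage of $N$ in the universal cover of $M$, for the action of $\pi_1M$. If the components of $N$ are $\pi_1$-injective, this is the sum of their own $L^2$-Betti numbers.

\begin{thm}\label{leaf}
Let $\FF$ be a cooriented essential foliation of a closed connected manifold $M$, and let $N$ be a finite union of compact leaves, cooriented by $\FF$. Let $N'$ be a closed cooriented hypersurface, possibly empty, dual to the same class in $H^1(M;\Z)$ as $N$. Then
$$\bb_k(N\subset M)\le \bb_k(N'\subset M)\qquad\text{for every }k.$$
\end{thm}

In particular, all the numbers $\bb_k(N\subset M)$ vanish if $N$ is dual to $0$. For a $\pi_1$-injective surface without spherical components in an oriented $3$-manifold, $\bb_1=-\chi$, and one recovers Thurston's theorem. In that dimension, the relation between the Thurston norm and $L^2$-homology is known from the work of Friedl and L\"uck \cite{fl19} and of Herrmann \cite{her23}.

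\section{Haefliger structures, leaf spaces and $L^2$-homology}\label{recall}
This section fixes the vocabulary and recalls standard facts.

\subsubsection{Haefliger structures}
We describe them by their microfoliations, as in Section 2 of \cite{mei21}. A \emph{cooriented $\Gamma_1$-structure} on a closed manifold $M$ is the germ along $M\times0$ of a foliation of $M\times\R$ which is transverse to the factor $\R$, and cooriented by it. We call the structure \emph{essential} (resp. \emph{analytic}) if this foliation is essential (resp. transversely analytic) on some $M\times(-\epsilon,\epsilon)$. Analytic structures are essential by Theorem \ref{hae}.

Restrict to $M\times0$ the local first integrals which increase along $\R$. This gives local functions on $M$, well defined up to increasing reparametrizations of their values. Their critical points are the \emph{singularities} of the structure. A nondegenerate one is a \emph{Morse} singularity, and has a well-defined index.

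\subsubsection{Branched lines}\label{branched}
\begin{dfn}
A \emph{branched line} is a connected oriented smooth $1$-manifold $L$, not necessarily Hausdorff, with the following property. For every $z\in L$, the complement of $z$ has two components: one, $L_z^+$, contains the points just above $z$, and the other, $L_z^-$, contains the points just below $z$.
\end{dfn}

Let $U$ be a connected manifold without boundary, with a cooriented essential foliation. Then \emph{the space $L$ of the leaves of the universal cover $\tilde U$ is a branched line, on which $\pi_1U$ acts preserving the orientation.}

Indeed, a transversal meeting some leaf twice could be modified into a closed transversal, and $\tilde U$ has none. So each leaf meets each foliation chart in at most one plaque. It follows that small transversals provide charts for $L$, and that each leaf is a connected two-sided hypersurface, closed in $\tilde U$. Since $\tilde U$ is simply connected, the complement of such a hypersurface has two components, one on each side. Both are unions of leaves.

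\subsubsection{Arcs and segments}\label{arcs}
Let $L$ be a branched line. For $x\ne y$ in $L$, put $\varepsilon(x,y)=\pm1$ according as $y\in L_x^\pm$. The \emph{segment} $[x,y]$ consists of $x$, $y$, and the points which separate $x$ from $y$. Put $[x,x]=\{x\}$.

An \emph{arc} is a path $[0,1]\to L$ which is locally strictly increasing. After passing through a point $z$, an arc lies in $L_z^+$; it cannot come back to $z$, since it would have to arrive from $L_z^-$. Hence arcs are injective, and the image of an arc from $x$ to $y$ is $[x,y]$.

Write $x<y$ if there is an arc from $x$ to $y$. This is a strict partial order. It is open in $L\times L$: if $x<z<y$, the points close to $x$ are $<z$, and the points close to $y$ are $>z$.

General segments have the following well-known structure (compare \cite{bar98}, \cite{rss03}). A proof is given in the Appendix.

\begin{pro}\label{segment}
Let $x\ne y$ be points of a branched line.
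\begin{enumerate}
\item The set $[x,y]$ has a total order, ``from $x$ to $y$'', in which $w$ precedes or equals $w'$ if and only if $w\in[x,w']$. Exchanging $x$ and $y$ reverses this order. For $w\in[x,y]$, the sets $[x,w]$ and $[w,y]$ are the initial and final intervals determined by $w$, with the induced orders.
\item Call a pair $(a,b)$ of consecutive points of $[x,y]$ a \emph{jump}. There are finitely many jumps, and their number is even if and only if $\varepsilon(x,y)=-\varepsilon(y,x)$. If $x<y$, there is no jump.
\end{enumerate}
\end{pro}

\subsubsection{$L^2$-homology}\label{l2}
Our reference is \cite{luc02}, Chapter 1. Let a countable group $\pi$ act freely on a set $X$, with a finite set $X_0$ of orbit representatives. Let $(e_x)$ be the standard basis of $\ell^2X$. A closed invariant subspace $V\subset\ell^2X$, with orthogonal projection $p_V$, has the \emph{dimension}
$$\dim V=\sum_{x\in X_0}\Vert p_Ve_x\Vert^2 .$$
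This dimension is monotone and additive, and vanishes only for $V=0$. For a bounded equivariant operator $A$ defined on $V$,
\begin{equation}\label{rank}
\dim V=\dim\ker A+\dim\overline{AV}.
\end{equation}

Let $(W,W')$ be a compact triangulated pair, and $\hat W\to W$ a principal $\pi$-covering. Orient the simplices of $W$. Let $X_k$ be the set of the $k$-simplices of $\hat W$ which are not over $W'$. The spaces $\ell^2X_k$ form a chain complex. With $Z_k$ the cycles and $B_k$ the boundaries, put
$$H_k(W,W')=Z_k/\overline{B_k},\qquad b_k(W,W')=\dim Z_k-\dim\overline{B_k}.$$
These do not depend on the triangulation. The long sequence of a pair and the Mayer--Vietoris sequence are weakly exact, which means that each kernel is the closure of the preceding image. For the universal covering of a closed connected manifold $M$, one has $b_k(M)=\bb_k(M)$. These numbers are multiplied by the degree under finite coverings.

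\section{Morse maps to branched lines}

Let a countable group $\pi$ act on a branched line $L$ by orientation-preserving diffeomorphisms. Let $W$ be a compact manifold whose boundary is a disjoint union $\partial_-W\sqcup\partial_+W$ of closed manifolds, possibly empty. Let $\hat W\to W$ be a principal $\pi$-covering.

\begin{dfn}
A \emph{Morse map} is a smooth equivariant map $h:\hat W\to L$ such that
\begin{itemize}
\item The critical points of $h$ are interior, and nondegenerate in the charts of $L$;
\item $h$ is locally constant over $\partial W$;
\item $h$ increases on entering through $\partial_-W$, and decreases on entering through $\partial_+W$.
\end{itemize}
We write $c_k(h)$ for the number of orbits of critical points of index $k$.
\end{dfn}

\begin{TAP}
For every Morse map $h:\hat W\to L$ and every $k$,
$$b_k(W,\partial_-W)\le c_k(h).$$
\end{TAP}

This is proved in Section \ref{proof}. Theorem A is deduced from it in Subsection \ref{deduction}, and Theorem \ref{leaf} in Section \ref{leafsec}.

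\subsection{Toolbox}
In the first two tools, $W$ is triangulated and the chains are relative to $\partial_-W$.

\subsubsection{Bounding the homology by a kernel}\label{kernel}
Let $\psi$ be a bounded equivariant chain map of the complex $(\ell^2X_k)$, chain homotopic to the identity. Then $1-\psi_k$ maps $Z_k$ into $B_k$. By (\ref{rank}),
$$b_k(W,\partial_-W)\le\dim\ker(1-\psi_k).$$

\subsubsection{The chain map of a deformation}\label{carrier}
Let $\phi$ be a self-map of the pair $(W,\partial_-W)$, homotopic to the identity. Lifting the homotopy gives an equivariant lift $\hat\phi$. The \emph{carrier} of a point is the smallest closed simplex containing it.

Choose a simplicial approximation $s$ of $\phi$, defined on a subdivision of $W$. For each $p$, the point $s(p)$ lies in the carrier of $\phi(p)$, so that $s$ is homotopic to $\phi$ as a map of pairs. Subdivision, followed by the corresponding lift of $s$, defines a chain map $\psi$. It is given by finite matrices over $\Z[\pi]$, and is chain homotopic to the identity through such matrices. It has the following property.

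\smallskip
\noindent$(*)$ \emph{If a simplex $\rho$ occurs in $\psi(\sigma)$, then $\rho$ is a face of the carrier of $\hat\phi(p)$ for some $p\in\sigma$.}
\smallskip

Indeed, $\rho$ is the image of a simplex of the subdivision of $\sigma$, and one takes $p$ in the interior of that simplex.

\subsubsection{A uniform margin}\label{margin}
Lift a Riemannian metric from $W$ to $\hat W$. Let $\hat\phi$ be a continuous equivariant self-map of $\hat W$. Let $K\subset W$ be a compact set such that $h(\hat\phi(p))<h(p)$ for every $p$ over $K$. Then there is an $\eta>0$ such that
$$h(q')<h(p')$$
whenever $p$ is over $K$, $d(p,p')\le\eta$ and $d(\hat\phi(p),q')\le\eta$. This is because the order of $L$ is open and invariant, and $K$ is the image of a compact subset of $\hat W$.

\subsection{Proof of Theorem A as a corollary of A'}\label{deduction}
For (i), pass to a double covering if necessary, so that the foliation is cooriented. It remains essential. By \ref{branched}, the leaf space $L$ of $\tilde M$ is a branched line. The projection $\tilde M\to L$ is a Morse map without critical points, and A' gives $\bb_k(M)=0$.

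For (ii), apply \ref{branched} to $U=M\times(-\epsilon,\epsilon)$. The composite $\tilde M\to\tilde U\to L$ is a Morse map. Its critical points are the lifts of the singularities, with the same indices, and A' applies. \qed

\begin{proof}[Proof of Corollary \ref{top}]
(1) The number $\bb_1(M)$ depends only on $\pi_1M$. It is positive if this group has infinitely many ends, or has deficiency at least $2$ \cite{luc02}.

(2) By Atiyah's $L^2$-index theorem \cite{ati76}, the signature of a closed oriented $4m$-manifold is at most $\bb_{2m}(M)$ in absolute value.

(3) By Theorem 1.35 of \cite{luc02}, one has $\bb_0(M_i)=1/\vert\pi_1M_i\vert$ and
\begin{align*}
\bb_1(M)-\bb_0(M)&=1+\sum_{i=1,2}\big(\bb_1(M_i)-\bb_0(M_i)\big),\\
\bb_k(M)&=\bb_k(M_1)+\bb_k(M_2)\qquad(2\le k\le n-2).
\end{align*}
The first formula gives $1/\vert\pi_1M_1\vert+1/\vert\pi_1M_2\vert\ge1$. So both groups have order $2$, or one is trivial. The $L^2$-Betti numbers of a simply connected summand are its ordinary Betti numbers. They vanish for $2\le k\le n-2$ by the second formula, and for $k=1,n-1$ by Poincar\'e duality.
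\end{proof}

\begin{proof}[Proof of Corollary \ref{groups}]
Embed a finite presentation complex of $\pi$ in $\R^{n+1}$. The boundary of a regular neighborhood has fundamental group $\pi$ and even Euler characteristic. Take its connected sum with at least one copy of $\S^2\times\S^{n-2}$ and, if $n$ is even, with enough copies of $\S^2\times\S^{n-2}$ or $\S^3\times\S^{n-3}$ to make the Euler characteristic zero. By the last displayed formula, the result has $\bb_2\ge1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cob}]
The condition is necessary by Corollary \ref{top} (2), applied to each component. Conversely, Neumann \cite{neu71} proved that every oriented cobordism class of signature zero contains a manifold which fibres over the circle. Give this manifold an analytic structure, and approximate the fibration by an analytic submersion.
\end{proof}

\section{Proof of Theorem A'}\label{proof}

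\subsection{Ordering the leaves at random}

\begin{pro}\label{order}
Let $X$ be a countable $\pi$-set and $\ell:X\to L$ an equivariant map. There are a probability space $\Omega$ with a measure-preserving action of $\pi$, and total orders $\prec_\xi$ on $X$, depending measurably on $\xi\in\Omega$, such that for all $\xi\in\Omega$, $g\in\pi$ and $x,y\in X$:
\begin{enumerate}
\item $x\prec_\xi y$ if and only if $gx\prec_{g\xi}gy$;
\item If $\ell(x)<\ell(y)$, then $x\prec_\xi y$.
\end{enumerate}
\end{pro}

\begin{proof}
Let $J\subset L$ be the set of the points which belong to a jump of some segment with both ends in $\ell(X)$. By Proposition \ref{segment}, it is countable, and it is invariant. Let $\Omega$ be the set of injective maps $\xi:J\sqcup X\to[0,1]$. It has full measure for the product of Lebesgue measures, and $\pi$ acts on it by permuting the coordinates.

Fix $\xi$. For distinct $x,y\in\ell(X)$, put
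\begin{equation}\label{tau}
\tau(x,y)=\frac{\varepsilon(x,y)-\varepsilon(y,x)}2+\sum_{(a,b)}\sgn\big(\xi(b)-\xi(a)\big),
\end{equation}
where $(a,b)$ runs over the jumps of $[x,y]$, ordered from $x$ to $y$. By Proposition \ref{segment}, $\tau(y,x)=-\tau(x,y)$, and $\tau(x,y)=1$ if $x<y$. Moreover, $\tau(x,y)$ is always \emph{odd}. Indeed, the first term is $\pm1$ when the number of jumps is even, and is $0$ when that number is odd.

\begin{clm}\label{defect}
For distinct $x,y,z\in\ell(X)$, the sum $T=\tau(x,y)+\tau(y,z)+\tau(z,x)$ satisfies $\vert T\vert\le1$.
\end{clm}

Suppose first that one of the three points, say $y$, separates the two others. The jumps of $[x,z]$ are then those of $[x,y]$ together with those of $[y,z]$, so their contributions to $T$ cancel. Also
$$\varepsilon(x,y)=\varepsilon(x,z),\qquad\varepsilon(z,y)=\varepsilon(z,x),\qquad\varepsilon(y,x)=-\varepsilon(y,z).$$
Hence $T=\varepsilon(y,z)=\pm1$.

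Suppose now that none of the three points separates the two others. Then $\varepsilon(x,y)=\varepsilon(x,z)$, and likewise at $y$ and at $z$. So the first terms of (\ref{tau}) cancel in $T$. Define the three \emph{legs}
$$A_x=[x,y]\cap[x,z],\qquad A_y=[y,z]\cap[y,x],\qquad A_z=[z,x]\cap[z,y].$$
A point separating $x$ from $y$ separates $z$ from exactly one of them. Thus $[x,y]=A_x\sqcup A_y$, and similarly for the two other segments. By Proposition \ref{segment} (1), $A_x$ is an initial interval of both $[x,y]$ and $[x,z]$, and inherits the same order from both. The same holds for the other legs.

A jump contained in a leg is therefore counted twice in $T$, with opposite signs. What remains are the jumps joining two different legs. Two legs are joined by a jump exactly when both have a last point. If at most two legs have a last point, then at most one such jump exists, and $\vert T\vert\le1$. If the three legs have last points $a,b,c$, then
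$$T=\sgn(\xi(b)-\xi(a))+\sgn(\xi(c)-\xi(b))+\sgn(\xi(a)-\xi(c))=\pm1.$$
This proves the claim.

\medbreak
Since $\tau$ is antisymmetric and never zero, exactly one of $\tau(x,y)$ and $\tau(y,x)$ is positive. By the claim, the three terms of $T$ cannot all be positive. Hence the relation $\tau(x,y)>0$ is a total order on $\ell(X)$, and it extends $<$.

Finally, for $x,y\in X$, declare $x\prec_\xi y$ if either $\ell(x)\ne\ell(y)$ and $\tau(\ell(x),\ell(y))>0$, or $\ell(x)=\ell(y)$ and $\xi(x)<\xi(y)$. Each comparison depends measurably on finitely many coordinates of $\xi$. Property (1) holds because $\pi$ preserves $\varepsilon$, the segments and their jumps.
\end{proof}

\subsection{Triangular operators}

\begin{pro}\label{triangular}
Let $\pi$ act freely on $X$ with finitely many orbits, let $S\subset X$ be invariant, and let $\ell:X\to L$ be equivariant. Let $A$ be a bounded equivariant operator on $\ell^2X$. Assume that for every $x\notin S$, the vector $Ae_x-e_x$ is supported on $\{y\in X:\ell(y)<\ell(x)\}$. Then
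$$\dim\ker A\le\vert S/\pi\vert .$$
\end{pro}

\begin{proof}
Take the orders $\prec_\xi$ of Proposition \ref{order}, and let $R$ be the closure of the range of $A$. For $x\notin S$, let $V_x^\xi$ be the closed span of the vectors $Ae_y$ with $y\notin S$ and $y\prec_\xi x$. Let $\theta_x^\xi\in R$ be the component of $Ae_x$ orthogonal to $V_x^\xi$.

Every vector of $V_x^\xi$ is supported on $\{z:z\prec_\xi x\}$. Hence
$$\langle\theta_x^\xi,e_x\rangle=\langle Ae_x,e_x\rangle=1,$$
and we may put $u_x^\xi=\theta_x^\xi/\Vert\theta_x^\xi\Vert$. If $y\notin S$ and $y\prec_\xi x$, then $\theta_y^\xi\in V_x^\xi$, so $\theta_y^\xi$ is orthogonal to $\theta_x^\xi$. The order being total, $(u_x^\xi)_{x\notin S}$ is an orthonormal family in $R$.

The projection onto $V_x^\xi$ is a strong limit of projections onto finite spans, each of which depends on finitely many comparisons. So $u_x^\xi$ is measurable in $\xi$. Also $u_{gx}^{g\xi}=gu_x^\xi$. Therefore the function
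$$m(x,z)=\int_\Omega\vert\langle u_x^\xi,e_z\rangle\vert^2\,d\xi\qquad(x\in X\setminus S,\ z\in X)$$
satisfies $m(gx,gz)=m(x,z)$. Let $X_0$ be a set of orbit representatives. By Bessel's inequality, and then by the invariance of $m$,
$$\dim R=\sum_{z\in X_0}\Vert p_Re_z\Vert^2\ \ge\sum_{z\in X_0}\ \sum_{x\in X\setminus S}m(x,z)=\sum_{x\in X_0\setminus S}\ \sum_{z\in X}m(x,z).$$
Each inner sum on the right equals $1$, since $u_x^\xi$ is a unit vector. So $\dim R\ge\vert X_0\vert-\vert S/\pi\vert$, and (\ref{rank}) concludes.
\end{proof}

\subsection{Pushing the simplices down}
We now build a chain map to which Proposition \ref{triangular} applies, with one exceptional simplex for each critical point. When $h$ has no critical point, everything below that concerns boxes is void, and only the flow and the margin \ref{margin} are used. That case suffices for Theorem A (i) and for Theorem \ref{leaf}.

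\subsubsection{Boxes}
Let $n=\dim W$. The critical points of $h$ project to finitely many interior points of $W$. Around each of them, say of index $j$, the Morse lemma and a homothety give coordinates $(x,y)\in\R^{n-j}\times\R^j$ with the following property. Put
$$\Vert(x,y)\Vert=\max(\vert x\vert,\vert y\vert),\qquad Q_R=\{\Vert(x,y)\Vert\le R\},\qquad v=\vert x\vert^2-\vert y\vert^2 .$$
Then the box $Q_{100}$ is interior to $W$, and on each of its lifts, $h$ is a strictly increasing function of $v$. We take the boxes $Q_{100}$ of the different critical points to be disjoint. Let
$$D=\{x=0,\ \vert y\vert\le10\}$$
be the descending disk. We use the same notation at every critical point, and in every lifted box.

\subsubsection{A first deformation}
The sign of the derivative of $h$ along a tangent vector of $W$ is well defined. By a partition of unity, choose a vector field $\nabla$ on $W$ along which $h$ has negative derivative away from the critical points, and which equals $(\log2)(-x,y)$ on each $Q_{50}$. It points outwards along $\partial_-W$ and inwards along $\partial_+W$.

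Let $\nabla^1$ be the time-one map of its flow, the orbits being stopped when they reach $\partial_-W$. This map is continuous, by transversality to the boundary. On $Q_{25}$, it is $(x,y)\mapsto(x/2,2y)$.

Let $r$ be the identity outside the boxes $Q_{20}$, and be given in each of them by $r(x,y)=(\lambda(x,y)x,y)$. Here $\lambda$ is continuous, with values in $[0,1]$, equal to $0$ on $Q_{10}$ and to $1$ on $\partial Q_{20}$. The map $r$ does not increase $v$, and it sends $Q_{10}$ into $D$. Put
$$\phi_0=r\circ\nabla^1 .$$

Let $K$ be the compact set of the points which are interior to no box $Q_2$, and whose orbit is not stopped before time $1$. Over $K$, one has $h\circ\hat\phi_0<h$. Fix the margin $\eta$ given by \ref{margin} for $\hat\phi_0$ and $K$.

\subsubsection{The triangulation and the final deformation}
Triangulate $W$ so that
\begin{itemize}
\item $\partial_-W$ and the disks $D$ are subcomplexes;
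\item Each critical point, of index $j$, is interior to a $j$-simplex $\sigma_0$ of its disk $D$;
\item The simplices of $\hat W$ have diameter at most $\eta$;
\item The simplices meeting a box $Q_{40}$ have diameter less than $1/10$ in its coordinates.
\end{itemize}
To do so, subdivide a triangulation satisfying the first condition, and then move it by a small isotopy preserving the disks. For $j=0$, the disk $D=\sigma_0$ is a vertex.

Let $\kappa$ be the identity outside the boxes $Q_2$, and a radial expansion of each of them. Precisely, $\kappa(p)$ is a positive multiple of $p$ with $\Vert p\Vert\le\Vert\kappa(p)\Vert\le2$, for $p\in Q_2$. We choose this expansion so strong that $\Vert\kappa(p)\Vert\ge1$ for every $p\in(D\cap Q_2)\setminus\Int\sigma_0$. Put
$$\phi=\phi_0\circ\kappa .$$
This map is homotopic to the identity rel. $\partial_-W$, through the flow and through linear homotopies inside the boxes. Let $\psi$ be the chain map associated with it in \ref{carrier}.

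\subsubsection{Levels}
Call a simplex of $\hat W$ \emph{central} if it meets a lifted box $Q_2$. Call it \emph{lateral} if it is central and not contained in the corresponding disk $D$. Define the \emph{level} $\ell(\sigma)\in L$ of a simplex $\sigma$ as follows.
\begin{itemize}
\item If $\sigma$ is not lateral, $\ell(\sigma)$ is the value of $h$ at its barycenter.
\item If $\sigma$ is lateral, $\ell(\sigma)$ is the value of $h$ on the set $\{v=10\}$ of its lifted box.
\end{itemize}
The map $\ell$ is equivariant.

\begin{lem}\label{down}
Let $\sigma$ and $\rho$ be simplices which are not over $\partial_-W$, such that $\rho$ occurs in $\psi(\sigma)$. If $\sigma$ is not a lift of one of the simplices $\sigma_0$, then $\ell(\rho)<\ell(\sigma)$.
\end{lem}

\begin{proof}
Take $p\in\sigma$ as in $(*)$. Since $\partial_-W$ is a subcomplex, $\hat\phi(p)$ is not over it. Likewise, if $\hat\phi(p)$ lies in a lifted disk $D$, then $\rho\subset D$.

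\emph{First case: $\sigma$ is central.} Then $p$ and $\kappa(p)$ lie in $Q_3$. So $\nabla^1(\kappa(p))$ lies in $Q_6$, and $\hat\phi(p)\in D$. Hence $\rho\subset D$, and $v\le0$ at its barycenter. If $\sigma$ is lateral, this already gives $\ell(\rho)<\ell(\sigma)$.

If $\sigma$ is not lateral, it lies in $D$ and misses $\Int\sigma_0$. Write $p=(0,y)$. By the choice of $\kappa$, we have $\hat\phi(p)=(0,y')$ with
$$\vert y'\vert\ge2\max(1,\vert y\vert)\ge\vert y\vert+1 .$$
The barycenters of $\sigma$ and $\rho$ lie in $D$, within $1/10$ of $p$ and of $\hat\phi(p)$ respectively. So $v$ is smaller at the barycenter of $\rho$.

\emph{Second case: $\sigma$ is not central.} Then $\hat\phi(p)=\hat\phi_0(p)$. The orbit of $p$ has not been stopped, so $p$ is over $K$. If $\rho$ is not lateral, the choice of $\eta$ gives $\ell(\rho)<\ell(\sigma)$.

If $\rho$ is lateral, then $\hat\phi_0(p)\in Q_3\setminus D$. The map $r$ preserves $Q_{20}$, is the identity outside, and does not change $y$. So $\nabla^1(p)=(x,y)$ lies in $Q_{20}$, with $\vert y\vert\le3$. This point is not in $Q_{10}$, which $r$ sends into $D$. Hence $\vert x\vert>10$, and $p=(2x,y/2)\in Q_{40}$. At the barycenter of $\sigma$, we get $v\ge19^2-2^2>10$. Again $\ell(\rho)<\ell(\sigma)$.
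\end{proof}

Fix $k$. Let $S\subset X_k$ consist of the lifts of the simplices $\sigma_0$ attached to the critical points of index $k$. It has $c_k(h)$ orbits. By Lemma \ref{down}, the operator $A=1-\psi_k$ on $\ell^2X_k$ satisfies the hypothesis of Proposition \ref{triangular}. With \ref{kernel}, this gives
$$b_k(W,\partial_-W)\le\dim\ker(1-\psi_k)\le c_k(h).$$
Theorem A' is proved. \qed

\section{Proof of Theorem \ref{leaf} as a corollary of A'}\label{leafsec}
Put $\pi=\pi_1M$. Every space in this section maps to $M$, and its homology is taken for the principal $\pi$-covering pulled back from $\tilde M$. In particular, $b_k(N)=\bb_k(N\subset M)$, and similarly for $N'$.

By the Pontryagin--Thom construction, there are smooth maps $f,f':M\to\R/\Z$ having $0$ as a regular value, with $f^{-1}(0)=N$ and $f'^{-1}(0)=N'$ as cooriented hypersurfaces. They define the same class in $H^1(M;\Z)$. So $f'=f+g$ modulo $1$, for some smooth $g:M\to\R$. Fix an integer $m>\max\vert g\vert$, and put
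$$Y=\{(p,t)\in M\times[-m,m]\ :\ f(p)=t\bmod1\}.$$
This is a compact manifold, and its projection to $M$ is an equidimensional immersion. Its boundary consists of $\partial_-Y=\{t=-m\}$ and $\partial_+Y=\{t=m\}$, each of which projects diffeomorphically onto $N$.

Let $L$ be the leaf space of $\tilde M$. Since $N$ is a union of leaves cooriented by $\FF$, the composite $\hat Y\to\tilde M\to L$ is a Morse map without critical points. Apply Theorem A' to it, once for each orientation of $L$. We get
$$b_k(Y,\partial_-Y)=b_k(Y,\partial_+Y)=0\qquad\text{for every }k.$$
So both maps $H_k(\partial_\pm Y)\to H_k(Y)$ are injective with dense image. In particular,
$$b_k(Y)=b_k(N).$$

The function $F(p,t)=t+g(p)$ is negative on $\partial_-Y$ and positive on $\partial_+Y$. It has $0$ as a regular value, and $F^{-1}(0)$ projects diffeomorphically onto $N'$. Put $Y_-=\{F\le0\}$ and $Y_+=\{F\ge0\}$. Since $Y_\pm$ contains $\partial_\pm Y$, each of the maps $H_k(Y_\pm)\to H_k(Y)$ has dense image. Hence $b_k(Y_\pm)\ge b_k(Y)$.

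Consider finally the weakly exact Mayer--Vietoris sequence
$$H_k(N')\longrightarrow H_k(Y_-)\oplus H_k(Y_+)\longrightarrow H_k(Y).$$
By (\ref{rank}), the kernel of the second map has dimension $b_k(Y_-)+b_k(Y_+)-b_k(Y)$. This kernel is the closure of the image of the first map. Therefore
$$b_k(N')\ \ge\ b_k(Y_-)+b_k(Y_+)-b_k(Y)\ \ge\ b_k(Y)=b_k(N).$$
Theorem \ref{leaf} is proved. \qed

\section{Appendix: segments in a branched line}
We prove Proposition \ref{segment}. Since $L$ is connected, there is a sequence $x=z_0,z_1,\dots,z_m=y$ in which any two consecutive points are comparable for $<$. Choose one with $m$ minimal. Let $J_i=[z_{i-1},z_i]$, the image of an arc. Minimality has three consequences, since otherwise the sequence could be shortened:
\begin{itemize}
\item The steps go alternately up and down;
\item $J_i\cap J_j=\emptyset$ for $j\ge i+2$;
\item $z_{i-1}\notin J_{i+1}$ and $z_{i+1}\notin J_i$.
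\end{itemize}

For $1\le i<m$, put $O_i=J_i\cap J_{i+1}$. Suppose for instance that $z_i$ is the upper end of both intervals. If $w\in O_i$, then $[w,z_i]\subset O_i$, by \ref{arcs}. Moreover, $w$ is the lower end of neither interval, so the points just below $w$ are also in $O_i$. Thus, in each of $J_i$ and $J_{i+1}$, the set $O_i$ is a proper, relatively open subinterval containing the endpoint $z_i$. Put $O_0=O_m=\emptyset$. Since $O_{i-1}$ and $O_i$ are disjoint,
$$I_i=J_i\setminus(O_{i-1}\cup O_i)$$
is a nonempty compact interval, possibly reduced to a point. The $I_i$ are pairwise disjoint, with $x\in I_1$ and $y\in I_m$.

Consider the path which runs through $J_1,\dots,J_m$ in turn. It visits each point of $\bigcup I_i$ exactly once, and changes sides there, except at its endpoints $x$ and $y$. Between $I_i$ and $I_{i+1}$, it runs through $O_i$ and back. So it crosses each point of $O_i\setminus\{z_i\}$ twice, and touches $z_i$ without crossing it. It visits no other point. A point other than $x$ and $y$ separates them exactly when the path crosses it an odd number of times. Hence
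$$[x,y]=I_1\sqcup\dots\sqcup I_m .$$

Order this set by the time of visit. The same count, applied to the part of the path between two points $w,w'$ of $[x,y]$, shows that $[w,w']$ is the interval between them for this order. This proves (1).

The only consecutive points are the last point of $I_i$ and the first point of $I_{i+1}$, so there are $m-1$ jumps. The path visits $x$ and $y$ only once. Hence its first step has direction $\varepsilon(x,y)$, and its last step has direction $-\varepsilon(y,x)$. As the directions alternate,
$$(-1)^{m-1}=-\varepsilon(x,y)\,\varepsilon(y,x).$$
Finally, $m=1$ if $x<y$. This proves (2). \qed

\end{document}
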